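\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\PsAut}{PsAut}
\DeclareMathOperator{\Eff}{Eff}
\DeclareMathOperator{\Nef}{Nef}
\DeclareMathOperator{\Amp}{Amp}
\DeclareMathOperator{\Mov}{Mov}
\DeclareMathOperator{\Bg}{Big}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ord}{ord}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}

\begin{document}
\title{Calabi--Yau fiber spaces and the cone conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
After a quasi-\'etale cover, the geometric generic fiber of a klt Calabi--Yau fiber space splits into rationally connected, abelian, symplectic and strict Calabi--Yau factors. Under standard abundance hypotheses, we show that the relative Morrison--Kawamata cone conjecture depends only on the strict Calabi--Yau factors. In particular, it holds in every dimension when there are none. The hypotheses are known in relative dimension at most three. We deduce that a minimal pair with such an Iitaka fibration has finitely many minimal models, finitely many real forms, and a finitely presented discrete automorphism group.
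\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{section-introduction}

Let $f:X\to S$ be a projective surjective morphism with connected fibers between normal quasi-projective complex varieties. Suppose that $X$ is $\QQ$-factorial, and let $\Delta$ be an effective $\QQ$-divisor such that $(X,\Delta)$ is klt and $K_X+\Delta$ is $\QQ$-linearly trivial over $S$. We call $f:(X,\Delta)\to S$ a \emph{klt Calabi--Yau fiber space}. In this paper, we reduce the cone conjecture for all such fiber spaces to the absolute conjecture for strict Calabi--Yau varieties.
\smallskip

Fiber spaces are the setting in which the conjecture bears on varieties of every Kodaira dimension. Indeed, the Iitaka fibration of a good minimal model is a Calabi--Yau fiber space, and the other minimal models are the chambers of its relative movable cone.
\medskip

\noindent{\bf The Morrison--Kawamata Cone Conjecture.}
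In $N^1(X/S)$, let $\Nef(X/S)$ be the nef cone, $\Mov(X/S)$ the closed movable cone, and $\Eff(X/S)$ the cone generated by effective divisors. A superscript $e$ denotes intersection with $\Eff(X/S)$. A \emph{pseudo-automorphism} is a birational self-map that is an isomorphism in codimension one. An \emph{SQM} of $X$ is a $\QQ$-factorial variety $X'$, projective over $S$, together with an isomorphism in codimension one $X\dashrightarrow X'$ over $S$. As in \cite{LiZheng}, the groups $\Aut(X/S,\Delta)$ and $\PsAut(X/S,\Delta)$ consist of the maps over $S$ that preserve the support of $\Delta$. Fundamental domains always refer to the images of these groups in $\GL(N^1(X/S))$.

\begin{conjecture}[Morrison, Kawamata, Totaro \cite{Morrison,Kawamata,Totaro}]\label{conj}
Let $f:(X,\Delta)\to S$ be a klt Calabi--Yau fiber space.
\begin{enumerate}
\item The group $\Aut(X/S,\Delta)$ has a rational polyhedral fundamental domain on $\Nef(X/S)^e$, and finitely many orbits on the faces defined by contractions.
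\item The group $\PsAut(X/S,\Delta)$ has a rational polyhedral fundamental domain on $\Mov(X/S)^e$, and finitely many orbits on the nef cones of the SQMs of $X$.
\end{enumerate}
\end{conjecture}

When $S$ is a point, the conjecture is known for surface pairs \cite{Totaro} and abelian varieties \cite{PS}. Its version for the rational hulls of the cones is known for hyperk\"ahler manifolds \cite{Markman,AV} and for terminal primitive symplectic varieties with $b_2\ge5$ \cite{LMP}. Coskun and Prendergast-Smith \cite{CPS} treated certain blowups of Fano manifolds of index $n-1$. Recently, F.~Xu \cite{Xu} proved the conjecture for all rationally connected pairs, assuming the existence of good minimal models. Gachet \cite{Gachet} proved descent to finite quotients for varieties whose movable cone is ``well-clipped''.

The relative conjecture was studied by Kawamata \cite{Kawamata} for threefolds, by Filipazzi--Hacon--Svaldi \cite{FHS} for elliptic fibrations, and by Moraga--Stark \cite{MS} in relative dimension two. Li--Zhao \cite{LiZhao} and Li--Zheng \cite{LiZheng} related it to the action of $\PsAut(X/S,\Delta)$ on the cones of the generic fiber. We rely on their work in the last step of the proof.
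\smallskip

To state our result, let $(Y,B)$ be the geometric generic fiber of $f$. We regard it as a complex pair through an isomorphism $\overline{\CC(S)}\cong\CC$. By the decomposition theorems of H\"oring--Peternell \cite{HP} and Matsumura--Wang \cite{MW}, it has a finite cover, \'etale in codimension one, of the form
\begin{equation}\label{decomposition}
(F,B_F)\times A\times\prod_i Y_i\times\prod_j Z_j .
\end{equation}
Here $(F,B_F)$ is a rationally connected klt Calabi--Yau pair, $A$ is an abelian variety, the $Y_i$ are irreducible symplectic varieties, and the $Z_j$ are irreducible Calabi--Yau varieties of dimension at least three. We fix such a cover with $\dim F$ minimal, and call the $Z_j$ the \emph{strict Calabi--Yau factors} of $f$.

We say that a projective klt Calabi--Yau pair has \emph{property} (C) if there is a cone spanned by finitely many effective Weil divisors whose translates under pseudo-automorphisms of the pair cover the big cone. This is a form of the effective cone conjecture of \cite{GLSW}.
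\smallskip

Conjecture \ref{conj} contains statements of abundance type, which we separate out. Let $d=\dim X-\dim S$.
\begin{itemize}
\item[(A1)] Projective log canonical pairs of dimension at most $d$ with pseudoeffective log canonical class have good minimal models.
\item[(A2)] On the quasi-\'etale covers of the symplectic factors $Y_i$, every rational pseudoeffective class is effective.
\end{itemize}
Both hold for $d\le3$. Proofs of (A1) in all dimensions have been announced; see \cite[\S1]{Xu} and \cite{Abundance}. Hypothesis (A2) is a form of the SYZ conjecture. It matters only when some $Y_i$ has dimension at least four, and it is necessary for (C) on those covers.

\begin{theorem}\label{main}
Let $f:(X,\Delta)\to S$ be a klt Calabi--Yau fiber space satisfying \textup{(A1)} and \textup{(A2)}. Suppose that $f$ has no strict Calabi--Yau factor or, more generally, that every quasi-\'etale cover of each such factor has property \textup{(C)}. Then Conjecture \ref{conj} holds for $f$. Moreover, $\PsAut(X/S,\Delta)$ has a rational polyhedral fundamental domain on $\Eff(X/S)$.
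\end{theorem}

There is no restriction on the base, the special fibers, the monodromy, the irregularity of the fiber, or the Betti numbers of the symplectic factors.

\begin{corollary}\label{main-corollary}
Let $(X,\Delta)$ be a projective $\QQ$-factorial klt pair with $K_X+\Delta$ semiample, whose Iitaka fibration satisfies the hypotheses of Theorem \ref{main}. Then:
\begin{enumerate}
\item $(X,\Delta)$ has finitely many minimal models up to isomorphism;
\item the group $\Aut(X,\Delta)/\Aut^0(X,\Delta)$ is finitely presented;
\item $(X,\Delta)$ has finitely many real forms.
\end{enumerate}
These conclusions are unconditional when $\kappa(K_X+\Delta)\ge\dim X-2$. They are also unconditional when $\kappa(K_X+\Delta)=\dim X-3$, unless the Iitaka fiber has a quasi-\'etale cover that is an irreducible Calabi--Yau threefold.
\end{corollary}

Parts (2) and (3) fail for non-minimal varieties, by examples of Lesieutre \cite{Lesieutre} and Dinh--Oguiso \cite{DO}.

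Theorem \ref{main} falls short of the full conjecture, since we do not prove (C) for strict Calabi--Yau varieties. It shows that, apart from abundance, they are the only remaining case.
\smallskip

The proof has two main steps. The first is a descent lemma for arbitrary cones of polyhedral type. It applies both to deck groups and to Galois groups, and it produces actual pseudo-automorphisms, not just linear transformations, even in the presence of an abelian factor. The second step combines Looijenga's criterion on extreme lattice points \cite{Looijenga} with the finiteness theorems of Birkar \cite{Birkar} and Serebrennikov \cite{Ser}. This turns the cone conjecture into a bound on volumes. For symplectic varieties, the bound follows from Minkowski's convex body theorem, so no global Torelli theorem is needed.
\smallskip

The paper is arranged as follows. In \S\ref{section-cones}, we prove the descent lemma. In \S\ref{section-volume}, we establish the volume criterion, and in \S\ref{section-factors} we treat the factors of \eqref{decomposition}. In \S\ref{section-generic}, we pass to the generic fiber of $f$. In \S\ref{section-movable}, we prove Theorem \ref{main} and Corollary \ref{main-corollary}.

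\section{Cones of polyhedral type}\label{section-cones}

In this section, $V$ is a finite-dimensional real vector space with a lattice $\Lambda$, and $C\subset V$ is a nonempty open convex cone containing no line. Let $C^+$ be the convex hull of the rational points of $\overline C$. Let $\Gamma\subset\GL(\Lambda)$ be a group preserving $C$. The action is of \emph{polyhedral type} if $\Gamma\cdot\Pi\supset C$ for some rational polyhedral cone $\Pi\subset C^+$. This property passes to subgroups of finite index, on replacing $\Pi$ by the sum of finitely many translates.

\begin{theorem}[Looijenga {\cite[3.8, 4.1, 4.14, 4.15]{Looijenga}}]\label{looijenga}
\leavevmode
\begin{enumerate}
\item The action is of polyhedral type if and only if $\Gamma$ has finitely many orbits on the extreme points of the convex hull of $C\cap\Lambda$.
\item If $\Pi\subset C^+$ is rational polyhedral and $\Gamma\cdot\Pi\supset C$, then $\Gamma\cdot\Pi=C^+$. In this case $\Gamma$ is finitely presented and has a rational polyhedral fundamental domain on $C^+$.
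\item For a rational polyhedral cone $\Pi\subset C^+$, only finitely many $\gamma\in\Gamma$ satisfy $\gamma\Pi\cap\Pi\cap C\neq\emptyset$.
\end{enumerate}
\end{theorem}

Part (3) is the Siegel property, applied to the faces of $\Pi$ that meet $C$.

Call an abelian group $M$ \emph{small} if multiplication by every positive integer has finite kernel and cokernel on $M$. Complex tori and finitely generated abelian groups are small. By the snake lemma, so is an abelian extension of one small group by another.

\begin{lemma}\label{cohomology}
If a finite group $G$ acts on a small abelian group $M$, then $H^1(G,M)$ is finite.
\end{lemma}

\begin{proof}
Let $n=|G|$. Multiplication by $n$ factors as
\[
H^1(G,M)\longrightarrow H^1(G,nM)\longrightarrow H^1(G,M).
\]
Both maps have finite kernel, because $M[n]$ and $M/nM$ are finite. Their composition is zero.
\end{proof}

\begin{proposition}[Descent]\label{descent}
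Let $E\to\GL(\Lambda)$ be a group homomorphism whose image $\Gamma$ preserves $C$. Suppose that $\Gamma\cdot\Pi\supset C$ for a rational polyhedral cone $\Pi\subset C^+$. Suppose also that the kernel contains, with finite index, a small abelian group $M$ that is normal in $E$. Let $G$ be a finite group.
\begin{enumerate}
\item There are finitely many conjugacy classes of homomorphisms $G\to E$.
\item If $G\subset E$ has centralizer $Z$, then there are $e_1,\dots,e_r\in E$ such that
\[
C\cap V^G\ \subset\ Z\cdot\bigcup_{k=1}^r\,(e_k\Pi\cap V^G).
\]
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\Theta$ be the set of homomorphisms $\theta:G\to E$ whose image fixes some point of $\Pi\cap C$. We claim that $\Theta$ consists of finitely many $M$-conjugacy classes.

By Theorem \ref{looijenga}(3), the images in $\Gamma$ of all the elements $\theta(g)$ lie in one finite set. The map $E/M\to\Gamma$ has finite kernel, so the members of $\Theta$ induce only finitely many homomorphisms $G\to E/M$. Fix one of these, with a lift $\theta_0$, and let $G$ act on $M$ by conjugation through $\theta_0$. Any other lift $\theta$ defines a cocycle $g\mapsto\theta(g)\theta_0(g)^{-1}$ with values in $M$. Two lifts are $M$-conjugate exactly when their cocycles are cohomologous. The claim follows from Lemma \ref{cohomology}.

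By averaging, the image of any homomorphism $G\to E$ fixes a point of $C$. Hence the homomorphism is conjugate to a member of $\Theta$. This proves (1).

For (2), put $\theta_e(g)=e^{-1}ge$ for $e\in E$. Choose $e_1,\dots,e_r$ so that every $\theta_e$ lying in $\Theta$ is $M$-conjugate to some $\theta_{e_k}$. Let $x\in C\cap V^G$, and write $x=ey$ with $y\in\Pi$. The image of $\theta_e$ fixes $y$. Hence there are $k$ and $a\in M$ such that
\[
e^{-1}ge=a^{-1}e_k^{-1}\,g\,e_ka\qquad\text{for all }g\in G.
\]
This says that $z=ea^{-1}e_k^{-1}$ lies in $Z$. Since $a$ acts trivially on $V$, we have $z^{-1}x=e_ky\in e_k\Pi$. Finally, $z^{-1}x\in V^G$ because $z$ commutes with $G$.
\end{proof}

\section{Divisors of bounded volume}\label{section-volume}

Let $(Y,B)$ be a complex projective klt Calabi--Yau pair. Covers and field extensions need not preserve $\QQ$-factoriality, so we work with Weil divisors. Let $N(Y)$ be the space of Weil $\RR$-divisors modulo numerically trivial $\RR$-Cartier divisors. It equals $N^1(Y')$ for any small $\QQ$-factorialization $Y'\to Y$. It contains the lattice of integral classes, the effective cone $\Eff(Y)$, and its interior $\Bg(Y)$.

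Let $P(Y,B)$ be the group of pseudo-automorphisms $g$ with $g_*B=B$. It has finite index in the group preserving the support of $B$, so either group may be used in the definition of (C). Since $\Eff(Y)\subset\Bg(Y)^+$, Theorem \ref{looijenga}(2) shows that
\begin{equation}\label{C-equivalent}
\text{(C)}\iff P(Y,B)\text{ acts on }\Bg(Y)\text{ with polyhedral type, and }\Bg(Y)^+=\Eff(Y).
\end{equation}

Suppose that $Y$ is $\QQ$-factorial. By \cite{BCHM}, applied to $K_Y+B+\epsilon D$ with $D$ effective, every big divisor $L$ has an ample model $\varphi:Y\dashrightarrow Z$. This map is a birational contraction. It gives the Zariski decomposition
\[
L=P_L+N_L,\qquad P_L=\varphi^*\varphi_*L,
\]
in which $N_L$ is effective and contracted by $\varphi$. The divisor $P_L$ has the same volume and ample model as $L$, and it is nef on some SQM of $Y$.
\smallskip

We use two finiteness theorems.
\begin{itemize}
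\item[(F1)] Fix $n$ and $v$. There is an integer $r$ such that $rH$ is very ample whenever $Z$ is a projective klt $n$-fold with $K_Z\sim0$ and $H$ is an ample $\QQ$-Cartier Weil divisor with $H^n\le v$. This follows from Birkar's boundedness theorem \cite[Corollaries 1.4 and 1.6]{Birkar}, the boundedness of Cartier indices in bounded families \cite[Lemma 2.24]{BirkarFano}, and effective base point freeness.
\item[(F2)] Let $T$ be a $\QQ$-factorial projective klt variety with $K_T\sim0$, and consider a projective family over a base of finite type. There is a base change of finite type over whose connected components the family is trivial, and whose image contains every point with fiber isomorphic to $T$ in codimension one. This is due to Serebrennikov \cite{Ser}; we use the formulation in \cite[Theorem 2.8]{Xu}.
\end{itemize}

\begin{proposition}\label{finite-orbits}
Let $Y$ be a $\QQ$-factorial projective variety with canonical singularities and $K_Y\sim0$, and let $v>0$. The classes of big Weil divisors $L$ with $\vol(L)\le v$ and $\lfloor N_L\rfloor=0$ form finitely many orbits under $P(Y,0)$.
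\end{proposition}

\begin{proof}
Let $\mu:T\to Y$ be a $\QQ$-factorial terminalization. Given $L$, let $\varphi:Y\dashrightarrow Z$ be its ample model, and put $H=\varphi_*L$. Then $Z$ is canonical, $K_Z\sim0$, and $H^n=\vol(L)\le v$. By (F1), the pairs $(Z,rH)$ are fibers of a polarized family of finite type.

After stratifying the base and making an \'etale base change, this family has a simultaneous $\QQ$-factorial terminalization \cite[Proposition 2.9]{Xu}. Write $Z^t\to Z$ for the resulting terminalization of $Z$, and $h$ for the pullback of the class of $rH$. Both $Z^t$ and $T$ are minimal models, so the induced map $\psi_L:T\dashrightarrow Z^t$ is an isomorphism in codimension one. Numerical classes are constant in a connected trivial family. Hence, by (F2), only finitely many pairs $(Z^t,h)$ occur up to isomorphism. Fix a representative of each.

Each pair $(Z^t,h)$ determines the finite set $\mathcal E$ of prime divisors contracted by $Z^t\to Z$. The map $\psi_L$ carries both the $\mu$-exceptional divisors and the components of $N_L$ into $\mathcal E$. Attach to $L$ the following data:
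\begin{itemize}
\item the pair $(Z^t,h)$;
\item the subset of $\mathcal E$ formed by the $\mu$-exceptional divisors;
\item the coefficients of $N_L$ along the other members of $\mathcal E$.
\end{itemize}
Since $rP_L$ is integral, these coefficients lie in $\frac1r\ZZ\cap[0,1)$. So there are finitely many possibilities.

If $L$ and $L'$ have the same data, then $\psi_{L'}^{-1}\psi_L$ is a pseudo-automorphism of $T$ that permutes the $\mu$-exceptional divisors. It is therefore a pseudo-automorphism of $Y$. It sends the class of $P_L$ to that of $P_{L'}$, and it sends $N_L$ to $N_{L'}$.
\end{proof}

\begin{corollary}[Volume criterion]\label{criterion}
Let $Y$ be as in Proposition \ref{finite-orbits}. Suppose that there is a constant $v$ with the following property: for every big Weil divisor $L$ with $\vol(L)>v$, there is a nonzero integral class $D$ such that $L+D$ and $L-D$ are big. Then $P(Y,0)$ acts on $\Bg(Y)$ with polyhedral type.
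\end{corollary}

\begin{proof}
Let $L$ be an extreme point of the convex hull of the big integral classes. By hypothesis, $\vol(L)\le v$. If a prime divisor $E$ had coefficient at least $1$ in $N_L$, then $L-E\ge P_L$ and $L+E$ would both be big, and $L$ would not be extreme. Hence $\lfloor N_L\rfloor=0$. Now apply Proposition \ref{finite-orbits} and Theorem \ref{looijenga}(1).
\end{proof}

\section{The factors}\label{section-factors}

In this section, we establish (C) for three of the four kinds of factor in \eqref{decomposition}, and then for the geometric generic fiber. Replacing a variety by a small $\QQ$-factorialization does not affect (C).
\medskip

\noindent{\bf (1) Symplectic varieties.}
The next statement needs neither (A1) nor (A2).

\begin{proposition}\label{symplectic}
Let $Y$ be a small $\QQ$-factorialization of an irreducible symplectic variety of dimension $2m$. Then $P(Y,0)$ acts on $\Bg(Y)$ with polyhedral type.
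\end{proposition}

\begin{proof}
We use the standard properties of the Beauville--Bogomolov--Fujiki form $q$; see \cite[\S5]{BL} and \cite{LMP}. On $N^1(Y)$ it has signature $(1,\rho-1)$, where $\rho$ is the Picard number. It is preserved by isomorphisms in codimension one. There is a constant $c>0$ such that $D^{2m}=c\,q(D)^m$ on $Y$ and on all its SQMs. Let $\mathcal P$ be the component of $\{q>0\}$ that contains the ample cone.

Let $L$ be big, and pass to an SQM on which $P_L$ is nef. There $\vol(L)=c\,q(P_L)^m$. Thus $q$ does not vanish on the convex cone of big movable classes, so $P_L\in\mathcal P$. The morphism defined by $P_L$ contracts $N_L$, so $P_L^{2m-1}\cdot N_L=0$. Differentiating the Fujiki relation gives $q(P_L,N_L)=0$. Hence $q(N_L)\le0$ and $q(L)\le q(P_L)$.

It follows that $\vol(L)\ge c\,q(L)^m$ on $\mathcal P\cap\Bg(Y)$. By continuity of the volume, this nonempty open subset of $\mathcal P$ is also closed in $\mathcal P$. Therefore $\mathcal P\subset\Bg(Y)$.

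For $P\in\mathcal P$, consider the bounded symmetric convex set
\[
K_P=\{x\in N^1(Y)\ :\ P+x\in\mathcal P\text{ and }P-x\in\mathcal P\}.
\]
The real orthogonal group of $q$ preserves Lebesgue measure and acts transitively on $\{q=1\}$. So the measure of $K_P$ is a fixed positive multiple of $q(P)^{\rho/2}$. By Minkowski's theorem, $K_{P_L}$ contains a nonzero integral class $D$ as soon as $\vol(L)=c\,q(P_L)^m$ exceeds a constant depending only on $Y$. The classes
\[
L\pm D=(P_L\pm D)+N_L
\]
are then big, and Corollary \ref{criterion} applies.
\end{proof}

By \eqref{C-equivalent} and (A2), every quasi-\'etale cover of a factor $Y_i$ has property (C).
\medskip

\noindent{\bf (2) Abelian varieties.}
Every effective divisor is nef, so (C) follows from Prendergast-Smith's theorem \cite{PS}.
\medskip

\noindent{\bf (3) Rationally connected pairs.}
Let $(F,B_F)$ be a rationally connected $\QQ$-factorial klt Calabi--Yau pair of dimension at most $d$. Under (A1), Xu's theorem \cite[Theorem 1.3]{Xu} provides a rational polyhedral cone $\Pi\subset\Mov(F)^e$ whose translates cover $\Mov(F)^e$.

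We pass to the effective cone as in \cite{GLSW}. By (A1) and the finiteness of models in a Shokurov polytope, the classes in $\Pi$ have finitely many ample models. Let $E_1,\dots,E_s$ be the prime divisors contracted by those models that are birational. If $L$ is big, then after applying a pseudo-automorphism we have $P_L\in\Pi$. Then $N_L$ is supported on the $E_k$. So the cone $\Pi+\sum\RR_{\ge0}E_k$ shows that (C) holds.

\begin{proposition}\label{geometric-fiber}
Under the hypotheses of Theorem \ref{main}, the geometric generic fiber $(Y,B)$ has property \textup{(C)}.
\end{proposition}

The proof uses the following description of the kernel of the action on $N(Y)$. It is valid for any projective klt Calabi--Yau pair. A pseudo-automorphism that fixes the numerical class of an ample divisor is an automorphism. The automorphisms of $(Y,B)$ fixing that class form an algebraic group with finitely many components. Its identity component $\Aut^0(Y,B)$ is an abelian variety \cite[Theorem 4.5]{JXu}. This group is divisible, so it acts trivially on the lattice in $N(Y)$. Thus Proposition \ref{descent} applies with $E=P(Y,B)$ and $M=\Aut^0(Y,B)$ whenever (C) holds.

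\begin{proof}
We first show that (C) descends along a Galois quasi-\'etale cover $\pi:(W',B')\to(W,B_W)$ with group $G$, where $B'=\pi^*B_W$. Pullback identifies $N(W)$ with $N(W')^G$. It identifies the big and effective cones of $W$ with the $G$-invariant parts of those of $W'$. An element of $P(W',B')$ that commutes with $G$ descends to an element of $P(W,B_W)$. If $\Pi\subset\Eff(W')$ is as in (C), then the cones $e_k\Pi\cap N(W')^G$ of Proposition \ref{descent}(2) are rational polyhedral and effective. Their sum shows that $(W,B_W)$ has (C).

Next, consider a product of the form \eqref{decomposition}. The resolutions of all factors other than $A$ have irregularity zero. Hence the class group of the product is the direct sum of the class groups of the factors. A class is big exactly when each of its components is big. So the product has (C) if each factor does.

The cover $Y'\to Y$ given by \eqref{decomposition} need not be Galois, so we refine it. Quasi-\'etale covers correspond to subgroups of finite index in the fundamental group of the smooth locus. Let $H'\subset H$ be the fundamental groups of the smooth loci of $Y'$ and $Y$. Then $H'=\prod H_k$, where the $H_k$ are the corresponding groups of the factors. Let $H''$ be the normal core of $H'$ in $H$, and put
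\[
H'''=\prod_k(H''\cap H_k).
\]
This group has finite index, is contained in $H''$, and is normal in $H'$. We obtain Galois quasi-\'etale covers $Y'''\to Y''$ and $Y''\to Y$, where $Y'''$ is a product of quasi-\'etale covers of the factors of $Y'$.

The cover of $F$ is still rationally connected. Otherwise the decomposition theorem, applied to it, would contradict the minimality of $\dim F$. The covers of the other factors are again abelian, irreducible symplectic or irreducible Calabi--Yau. By cases (1)--(3) and the hypothesis on the $Z_j$, every factor of $Y'''$ has (C). Hence so do $Y'''$, $Y''$ and $Y$, with their boundaries.
\end{proof}

\section{The generic fiber}\label{section-generic}

In this section, we descend from $(Y,B)$ to the generic fiber $(X_\eta,\Delta_\eta)$ over $K=\CC(S)$. We then extend pseudo-automorphisms from $X_\eta$ to $X$. Let $P_\eta$ be the group of pseudo-automorphisms of $X_\eta$ over $K$ that preserve $\Delta_\eta$.

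\begin{proposition}\label{generic-fiber}
If $(Y,B)$ has property \textup{(C)}, then there is a rational polyhedral cone in $\Eff(X_\eta)$ whose $P_\eta$-translates cover $\Bg(X_\eta)$.
\end{proposition}

\begin{proof}
By Theorem \ref{looijenga}(2), the image $\Gamma$ of $P(Y,B)$ in $\GL(N(Y))$ is finitely generated. Choose lifts of finitely many generators, and finitely many divisors spanning $N(Y)$. Let $K'/K$ be a finite Galois extension over which they are all defined, and put $G=\Gal(K'/K)$.

The absolute Galois group of $K$ acts on $N(Y)$ through $G$. Since $X_\eta$ is $\QQ$-factorial, summing over Galois conjugates gives
\[
N^1(X_\eta)=N(Y)^G,\qquad \Eff(X_\eta)=\Eff(Y)^G,\qquad \Bg(X_\eta)=\Bg(Y)^G .
\]

Let $P'\subset P(Y,B)$ be the subgroup of maps defined over $K'$. The group $E=P'\rtimes G$ acts on $N(Y)$, preserving the lattice and the effective cone, and its image contains $\Gamma$. Let $\mathcal A$ be the abelian variety $\Aut^0(X_\eta,\Delta_\eta)$ over $K$. Then $M=\mathcal A(K')$ is normal in $E$, and it has finite index in the kernel of the action.

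By the Lang--N\'eron theorem, $M$ is an extension of a finitely generated group by the group of complex points of the $K'/\CC$-trace of $\mathcal A$. Hence $M$ is small, and Proposition \ref{descent}(2) applies to $G\subset E$. It gives a rational polyhedral cone in $\Eff(X_\eta)$ whose translates under the centralizer $Z$ of $G$ cover $\Bg(X_\eta)$.

An element of $P'$ commutes with $G$ exactly when it is defined over $K$. So $P_\eta=Z\cap P'$, and this group has finite index in $Z$.
\end{proof}

The next lemma is the usual lifting argument; compare \cite{LiZhao,LiZheng}. We include a proof because $(X,\Delta)$ need not be terminal.

\begin{lemma}\label{lifting}
A subgroup of finite index in $P_\eta$ acts on $X$ by pseudo-automorphisms that preserve $\Delta$.
\end{lemma}

\begin{proof}
Choose $m>0$, a rational $m$-canonical form $\omega$ on $X$, and a Cartier divisor $D$ on $S$ such that $\operatorname{div}(\omega)+m\Delta=f^*D$. The log discrepancy of a prime divisor $E$ over $X$ is
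\[
a(E)=1+\tfrac1m\bigl(\ord_E(\omega)-\ord_E(f^*D)\bigr).
\]
An element $g\in P_\eta$ multiplies $\omega$ by an element of $K^*$. By the finiteness of log pluricanonical representations \cite{FG}, applied to $(Y,B)$, this element is a root of unity. Since $g$ is a birational map over $S$, the formula shows that it preserves all log discrepancies.

Let $\mathcal D$ be the set of prime divisors $E$ over $X$ with $a(E)\le1$. It consists of the prime divisors on $X$ and a finite set $\mathcal E$ of exceptional divisors \cite[Proposition 2.36]{KM}. For a scheme point $s\in S$, let $\mathcal D_s\subset\mathcal D$ be the subset of divisors whose center on $S$ has generic point $s$. The group $P_\eta$ permutes each $\mathcal D_s$.

If $s\ne\eta$, then $\mathcal D_s$ is finite. So a subgroup of finite index fixes every member of $\mathcal E$ that does not dominate $S$. The members that dominate $S$ are permuted by $P_\eta$, because it acts on $X_\eta$ by pseudo-automorphisms. Thus our subgroup preserves $\mathcal E$, and therefore it preserves the set $\mathcal D\setminus\mathcal E$ of prime divisors on $X$. It also preserves $\Delta$, whose coefficient along $E$ is $1-a(E)$.
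\end{proof}

\section{The movable cone and the nef cone}\label{section-movable}

We can now prove the main results. Let $\Gamma$ be the image of $\PsAut(X/S,\Delta)$ in $\GL(N^1(X/S))$. The relative effective and movable cones may contain lines, so Theorem \ref{looijenga} does not apply to them directly. We use the following result instead. Let $\operatorname{res}$ denote restriction to $N^1(X_\eta)$. Let $p$ be the quotient map by the largest linear subspace contained in $\Mov(X/S)$. This subspace is rational under (A1) \cite[\S2.2]{LiZheng}.

\begin{theorem}[Li--Zheng {\cite[Theorem 1.1]{LiZheng}}]\label{lizheng}
\leavevmode
\begin{enumerate}
\item If $\operatorname{res}(\Eff(X/S))=\operatorname{res}(\overline{\Eff(X/S)})^+$, and $\Gamma$ acts on this cone with polyhedral type, then $\Gamma$ has a rational polyhedral fundamental domain on $\Eff(X/S)$.
\item If $p(\Mov(X/S)^e)=p(\Mov(X/S))^+$, and $\Gamma$ acts on this cone with polyhedral type, then $\Gamma$ has a rational polyhedral fundamental domain on $\Mov(X/S)^e$.
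\end{enumerate}
\end{theorem}

We also use the standard consequence of (A1) for Shokurov polytopes \cite[\S2]{LiZhao}. Let $\Pi\subset\Eff(X/S)$ be a rational polyhedral cone. Then $\Pi\cap\Nef(X'/S)$ is rational polyhedral for every SQM $X'$, and finitely many of these cones cover $\Pi\cap\Mov(X/S)$.

\begin{proof}[Proof of Theorem \ref{main}]
\emph{The effective cone.} Combine Propositions \ref{geometric-fiber} and \ref{generic-fiber} with Lemma \ref{lifting}. We obtain a rational polyhedral cone in $\Eff(X_\eta)$ whose $\Gamma$-translates cover $\Bg(X_\eta)$. By Theorem \ref{looijenga}(2), we have $\Eff(X_\eta)=\Bg(X_\eta)^+$. Since $\operatorname{res}(\Eff(X/S))=\Eff(X_\eta)$, Theorem \ref{lizheng}(1) gives a rational polyhedral fundamental domain $\Pi$ for $\Eff(X/S)$.
\smallskip

\emph{The movable cone.} Choose SQMs $X_1,\dots,X_r$ whose nef cones cover $\Pi'=\Pi\cap\Mov(X/S)$. The cone $\Pi'$ is rational polyhedral, and its translates cover $\Mov(X/S)^e$. So the translates of $p(\Pi')$ cover the interior of $p(\Mov(X/S))$. By Theorem \ref{looijenga}(2), their union is $p(\Mov(X/S))^+$. Theorem \ref{lizheng}(2) now gives the fundamental domain.

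The ample cone of any SQM has a translate that meets some $\Nef(X_k/S)$. Being open, that translate meets $\Amp(X_k/S)$, and therefore equals it. This proves Conjecture \ref{conj}(2).
\smallskip

\emph{The nef cone.} For each $k$ such that $\Amp(X_k/S)$ is a translate of $\Amp(X/S)$, choose $\gamma_k\in\Gamma$ with $\gamma_k\Amp(X/S)=\Amp(X_k/S)$. The cone
\[
\Pi''=\sum_k\bigl(\gamma_k^{-1}\Pi\cap\Nef(X/S)\bigr)
\]
is rational polyhedral and lies in $\Nef(X/S)^e$.

Let $H$ be ample over $S$. Then $\gamma H\in\Pi\cap\Nef(X_k/S)$ for some $\gamma\in\Gamma$ and some $k$. As above, $\gamma\Amp(X/S)=\Amp(X_k/S)$. So $\gamma_k^{-1}\gamma$ preserves the ample cone and comes from an automorphism. It carries $H$ into $\Pi''$. By Theorem \ref{looijenga}(2),
\[
\Aut(X/S,\Delta)\cdot\Pi''=\Amp(X/S)^+,
\]
and this cone has a rational polyhedral fundamental domain.

The displayed equality shows that $\Amp(X/S)^+\subset\Nef(X/S)^e$. Conversely, every effective nef class lies in one of the rational polyhedral cones $\gamma\Pi\cap\Nef(X/S)$. So the two cones are equal.

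Finally, the relative interior of each face of $\Pi''$ lies in the relative interior of a single face of $\Nef(X/S)^e$. Since $\Pi''$ has finitely many faces, there are finitely many orbits of faces. This proves Conjecture \ref{conj}(1).
\end{proof}

\begin{proof}[Proof of Corollary \ref{main-corollary}]
Let $f:X\to S$ be the Iitaka fibration. The $\QQ$-factorial minimal models of $(X,\Delta)$ are SQMs of $X$ over $S$, so (1) follows from Theorem \ref{main}.

Let $E$ be the group of holomorphic and antiholomorphic automorphisms of $(X,\Delta)$. It preserves $f$, so it acts on $N^1(X/S)$ and on $\Amp(X/S)$. By \cite{FG}, the holomorphic automorphisms over $S$ form a subgroup of finite index in $E$. Hence the action of $E$ on $\Amp(X/S)$ is of polyhedral type, by Theorem \ref{main}.

Let $\mathcal A=\Aut^0(X_\eta,\Delta_\eta)$, and let $M$ be the intersection of $\mathcal A(K)$ with the kernel of this action. The group $M$ is normal in $E$. It has finite index in the kernel, since an automorphism over $S$ lying in the kernel fixes an ample class on $X_\eta$.

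Let $T\subset\mathcal A(K)$ be the group of complex points of the $K/\CC$-trace. It is divisible, so it has no proper subgroup of finite index and acts trivially on any lattice. By Lemma \ref{lifting}, it acts on $(X,\Delta)$ by pseudo-automorphisms. These fix an ample class, so $T\subset M$ and $T\subset\Aut^0(X,\Delta)$. By the Lang--N\'eron theorem, $M/T$ is finitely generated. In particular, $M$ is small.

The group $E/T$ is an extension of the image of $E$ in $\GL(N^1(X/S))$ by a finitely generated virtually abelian group. By Theorem \ref{looijenga}(2), it is finitely presented. The connected group $\Aut^0(X,\Delta)$ lies in the kernel of the action. It is generated by divisible subgroups, so its image in the virtually abelian group is trivial. Hence $\Aut^0(X,\Delta)=T$. Since $\Aut(X,\Delta)$ has index at most two in $E$, this proves (2).

Real forms of $(X,\Delta)$ correspond to conjugacy classes of antiholomorphic involutions in $E$. So (3) follows from Proposition \ref{descent}(1) with $G=\ZZ/2\ZZ$.

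For the last assertions, note that (A1) is known for $d\le3$. In that range the symplectic factors are K3 surfaces with rational double points, where (A2) follows from Zariski decomposition and Riemann--Roch. A strict Calabi--Yau factor can occur only if $d=3$ and it is the whole of the cover \eqref{decomposition}.
\end{proof}

\end{document}
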